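\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\dd}{\mathrm d}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\Reg}{\mathcal R}
\newcommand{\mean}{\mathfrak m}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{\sc Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}[theorem]{Convention}
\numberwithin{equation}{section}

\title{Nonnegatively curved manifolds with many flats}
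\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C20, 53C22, 53C24, 53D12}

\begin{document}

\begin{abstract}
We prove a rank rigidity theorem in nonnegative curvature that holds in all dimensions. A closed $n$-manifold with $\sec\geq0$ and $\Ric>0$ has rank at most $n/2$, and equality holds if and only if its universal covering is a Cheeger deformation of a product of $2$-spheres. We also show that, on any closed manifold with $\sec\geq0$ and rank $k$, every geodesic lies in a $k$-flat and the Ricci tensor has nullity at least $2k-n$ everywhere.
\end{abstract}

\maketitle

\section{Introduction}

On a closed manifold with $\sec\leq0$, the presence of parallel Jacobi fields along all geodesics forces the metric to be locally reducible or locally symmetric. For $\sec\geq0$, this conclusion has long been known to fail. In this paper, we ask what should replace it, and we give a complete answer for the largest possible rank.

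The \emph{rank} of a geodesic is the dimension of the space of parallel Jacobi fields along it, the velocity field included. The rank of a manifold $M$ is the minimum over all geodesics, and $M$ has \emph{higher rank} if $\rk M\geq2$. A \emph{$k$-flat} is a totally geodesic isometric immersion $\R^k\to M$.

The models in our main result are obtained as follows. Let $\Sigma_1,\dots,\Sigma_k$ be $2$-spheres with arbitrary Riemannian metrics, let $K_i$ be a Killing field on $\Sigma_i$, possibly zero, and let $(a_{il})$ be an invertible $k\times k$ matrix. The commuting Killing fields $\partial_{t_l}-\sum_i a_{il}K_i$ generate a free isometric $\R^k$-action on $\Sigma_1\times\dots\times\Sigma_k\times\R^k$. We call the Riemannian quotient
\begin{equation}\label{eq:model}
\big(\Sigma_1\times\dots\times\Sigma_k\times\R^k\big)/\R^k
\end{equation}
a \emph{Cheeger deformation of a product of $2$-spheres}, see \cite{cheeger}. It is diffeomorphic to $(S^2)^k$, and it is the Riemannian product if all $K_i$ vanish.

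\begin{mainthm}\label{thm:A}
Let $M$ be a closed $n$-dimensional Riemannian manifold with $\sec\geq0$ and $\Ric>0$. Then $\rk M\leq n/2$. Equality holds if and only if the universal covering of $M$ is isometric to a Cheeger deformation of a product of $2$-spheres.
\end{mainthm}

To our knowledge, this is the first classification result for nonnegatively curved manifolds in arbitrary dimension whose only hypothesis, besides the sign of curvature, is on the rank. No symmetry, analyticity, or regularity of the flats is assumed. In particular, the Killing fields $K_i$ are part of the conclusion. Some assumption on the Ricci tensor is needed, since a flat torus has rank $n$.

Rank rigidity goes back to Ballmann~\cite{ba} and Burns and Spatzier~\cite{busp}, who settled the case of finite volume and bounded nonpositive curvature. Their theorem builds on the structure theory in \cite{bbe,bbs}, and was extended by Eberlein and Heber~\cite{ebhe} and by Watkins~\cite{wa}. Without the assumption $\sec\leq0$, Eschenburg and Olmos~\cite{esol} and Molina and Olmos~\cite{mool} characterized symmetric spaces by requiring that flats exist and, respectively, intersect regularly or be compact. Bettiol and Schmidt~\cite{besc} proved that a complete $3$-manifold of higher rank has reducible universal covering, with no further assumption. For the hyperbolic and spherical analogues of rank, see \cite{cns,ha,lin,scshsp,shspwi}.

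In the opposite direction, Heintze, and Spatzier and Strake~\cite{spst}, found closed irreducible manifolds with $\sec\geq0$ and higher rank that are not symmetric. The examples in \cite{spst} are bases of Riemannian submersions with small fibers, and \eqref{eq:model} is an instance of this construction. As pointed out in \cite{besc}, these examples may be the reason why rank rigidity in nonnegative curvature has remained largely unexplored. Theorem~\ref{thm:A} says that, in maximal rank, the construction of Spatzier and Strake is the only way for rigidity to fail.

The first difficulty is to produce flats. In nonpositive curvature, this is done with convexity arguments \cite{bbe}, and it was noted in \cite{mool} that there is no evident reason for parallel Jacobi fields to be integrable in general. Our second result overcomes this in any rank, and it contains the inequality in Theorem~\ref{thm:A}.

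\begin{mainthm}\label{thm:B}
Let $M$ be a closed $n$-dimensional Riemannian manifold with $\sec\geq0$ and rank $k$. Then every geodesic is contained in a $k$-flat, and the kernel of the Ricci tensor has dimension at least $2k-n$ at every point. In particular, $k\leq n/2$ if $\Ric>0$ at some point.
\end{mainthm}

Let us describe the strategy. As in \cite{besc}, we study the arrangement of all flats through a point. However, the argument in \cite{besc} relies on the fact that two great circles in $S^2$ always meet, and we need a substitute for it in higher dimensions.

The infinitesimal deformations of a generic $k$-flat form a vector space $V$ of dimension $2(n-k)$. Each direction $x\in\R^k$ in the flat defines a skew-symmetric form $\omega_x$ on $V$, namely the Wronskian of Jacobi fields along lines parallel to $x$. Recurrence shows that this linear family of forms does not depend on the base point, up to unipotent changes of basis (Proposition~\ref{prop:gauge}). A Maslov index argument then shows that the mean number of conjugate points in the direction $x$ is a \emph{piecewise linear} function of $x$. It can only break along hyperplanes on which the Pfaffian of $\omega_x$ vanishes (Proposition~\ref{prop:walls}). These hyperplanes play the role of the walls of Weyl chambers. There are at most $n-k$ of them, and Myers' theorem forces at least $k$.

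If $n=2k$, there are exactly $k$ walls, and $V$ splits accordingly (Proposition~\ref{prop:split}). Since a vector of rank $k$ lies in only one $k$-flat, the flats through a point cannot have an envelope. We deduce that they are spanned by lines in $k$ fixed $2$-planes (Propositions~\ref{prop:local} and~\ref{prop:global}). The resulting plane fields are the horizontal distributions of $k$ Riemannian submersions onto $2$-spheres, and the failure of these plane fields to be orthogonal produces the Killing fields $K_i$.

The deformations \eqref{eq:model} cannot be dropped from Theorem~\ref{thm:A}. They already occur in dimension $4$, the least dimension allowed by \cite{besc}.

\begin{mainthm}\label{thm:C}
For each $k\geq2$, the manifold $(S^2)^k$ admits irreducible metrics with $\sec\geq0$, $\Ric>0$, and rank $k$. Every closed $4$-manifold with $\sec\geq0$, $\Ric>0$, and higher rank is covered by $S^2\times S^2$.
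\end{mainthm}

Thus, none of the metrics with $\sec\geq0$ and $\Ric>0$ on $S^4$, $\C P^2$, or $\C P^2\#\pm\C P^2$ has higher rank. We stress that we do not classify manifolds with $2\leq\rk M<n/2$. This range contains the irreducible compact symmetric spaces of higher rank, as well as quotients by nonabelian groups, although the results of Sections~\ref{sec:structure} and~\ref{sec:index} apply to it. Our proof of the equality case also uses $\Ric>0$ at all points, and not just at one.

The paper is organized as follows. Section~\ref{sec:prelim} fixes notation and collects standard facts. In Section~\ref{sec:structure}, we construct the flats and their deformation spaces. The mean index is studied in Section~\ref{sec:index}, where Theorem~\ref{thm:B} is proved. Section~\ref{sec:maximal} describes the flats in manifolds of maximal rank. Theorems~\ref{thm:A} and~\ref{thm:C} are proved in Sections~\ref{sec:proofA} and~\ref{sec:examples}.

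\section{Preliminaries}\label{sec:prelim}

Throughout, $M$ is a closed connected smooth Riemannian $n$-manifold with $\sec\geq0$. We write $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$ and $R(X,Y,Z,W)=\langle R(X,Y)Z,W\rangle$. The geodesic with initial velocity $v$, not necessarily of unit length, is denoted by $\gamma_v$. The Jacobi operators $\mathcal J_v=R(\cdot,v)v$ are positive semidefinite, so
\begin{equation}\label{eq:crit}
R(w,v,v,w)=0\quad\Longrightarrow\quad R(w,v)v=0\ \text{ and }\ R(v,w)w=0.
\end{equation}

\subsection{Rank distribution}
For $0\neq v\in T_pM$, let $P_v\subset T_pM$ be the space of initial values of parallel Jacobi fields along $\gamma_v$, and set $\rk v=\dim P_v$. The rank is upper semicontinuous. Hence, the set $\Reg$ of \emph{regular vectors}, near which the rank is constant, is open and dense. It is invariant under scaling and under the geodesic flow.

The map $v\mapsto P_v$ is smooth on $\Reg$, cf.\ \cite{bbe}. Indeed, let $Q_w$ be the integral over $[-T,T]$ of the operators $\mathcal J_{\dot\gamma_w(t)}$, transported to the foot point of $w$. Given $v\in\Reg$, choose $T$ so that $\ker Q_v=P_v$. For $w$ near $v$, we have $P_w\subset\ker Q_w$ and $\dim\ker Q_w\leq\rk v=\rk w$. So $P_w$ is the kernel of a smooth operator of constant rank.

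\subsection{Flats and Jacobi sections}
A subspace $\sigma\subset T_pM$ is \emph{tangent to a flat} if the restriction of $\exp_p$ to $\sigma$ is a flat. This is a closed condition on $\sigma$, and it implies $\sigma\subset P_w$ for all $0\neq w\in\sigma$.

\begin{convention}
Given a flat $F\colon\R^m\to M$, we denote points of $\R^m$ by $q$, and constant vector fields by $x,y,z$. Vectors are identified with their images under $\dd F$, and $\nu$ is the normal bundle of $F$.
\end{convention}

A \emph{Jacobi section} is a section $\xi$ of $\nu$ that restricts to a Jacobi field on every line, that is, $\nabla_x\nabla_x\xi+R(\xi,x)x=0$ for all $x$. For instance, the normal component of the variation field of a variation of $F$ through flats is a Jacobi section. Given two Jacobi sections, set
\begin{equation}\label{eq:omega}
\omega^q_x(\xi,\eta)=\langle\nabla_x\xi,\eta\rangle(q)-\langle\xi,\nabla_x\eta\rangle(q).
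\end{equation}
The Jacobi equation gives $\omega_x^{q+tx}=\omega_x^q$. In other words, \eqref{eq:omega} is a Killing $1$-form on $\R^m$. In particular, it is linear in $x$ and affine in $q$.

\subsection{Morse index}
For $w\in TM$, let $N(w)$ be the number of conjugate points of $\gamma_w(0)$ along $\gamma_w$ at times $t\in(0,1]$, counted with multiplicity. This is the index plus the nullity of the segment $\gamma_w|_{[0,1]}$. We use the following standard properties.
\begin{enumerate}
\item[(N1)] $N$ is unchanged if the segment is reversed. It is at least the sum of the indices of any family of nonoverlapping subsegments.
\item[(N2)] On a compact subset of $TM$, the values of $N$ at any two sufficiently close vectors differ by at most $n$.
\item[(N3)] There is $C>0$ such that $N(w)\leq C(1+|w|)$. If $\Ric>0$, there is $c>0$ such that $N(w)\geq c|w|-1$.
\end{enumerate}
Here, (N2) holds because the index is lower semicontinuous, $N$ is upper semicontinuous, and the nullity is less than $n$. The bounds in (N3) follow from the comparison theorems of Morse--Schoenberg and Myers.

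\subsection{Maslov index}
A compatible complex structure on a symplectic vector space $(E,\omega)$ of dimension $2r$ identifies its Lagrangian Grassmannian with $\mathsf U(r)/\mathsf O(r)$. The \emph{winding} of a path of Lagrangians is the total change of $\frac1{2\pi}\arg\det^2$ along it. It is additive under direct sums, and changes sign when $\omega$ and the complex structure do. The following facts can be found in \cite{arnold,duistermaat,rosa}.
\begin{enumerate}
\item[(M1)] For every Lagrangian $\Lambda_0$, the winding differs from the Maslov index relative to $\Lambda_0$ by an amount bounded in terms of $r$. This Maslov index does not depend on the complex structure. It is unchanged if the path is acted on by a path of symplectic maps that preserve $\Lambda_0$.
\item[(M2)] Let $E$ be the solution space of a Jacobi equation, with the Wronskian as symplectic form. The winding of $t\mapsto\{J\in E:J(t)=0\}$, $t\in[0,1]$, differs from the number of conjugate points by an amount bounded in terms of $r$.
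\end{enumerate}
We fix the sign of the winding so that (M2) holds.

\section{Structure of nonnegatively curved manifolds with higher rank}\label{sec:structure}

\subsection{Totally geodesic flats}
We first integrate the rank distribution.

\begin{proposition}\label{prop:flats}
If $v\in\Reg$, then $P_v$ is tangent to a flat $F_v$, and $P_w=P_v$ for all $w\in P_v$ near $v$.
\end{proposition}

\begin{proof}
Let $E$ and $\bar E$ be parallel Jacobi fields along $\gamma=\gamma_v$, and set $\rho=R(\dot\gamma,\bar E)E$. By \eqref{eq:crit}, $\rho$ is skew-symmetric in $E$ and $\bar E$. Given a variation $\gamma_s$ of $\gamma$ by geodesics, with variation field $J$, extend $E$ smoothly to parallel Jacobi fields $E_s$ along $\gamma_s$. Let $Y_J$ be the component of $\nabla_sE_s|_{s=0}$ orthogonal to $P_{\dot\gamma}$. Then $Y_J(t)$ is the derivative of the distribution $P$ in the direction $(J(t),J'(t))\in T_{\dot\gamma(t)}TM$, applied to $E(t)$. Moreover, $Y_J'$ is the component of $R(\dot\gamma,J)E$ orthogonal to $P_{\dot\gamma}$.

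Let $Y_0$ and $Y_1$ correspond to $J=\bar E$ and $J=t\bar E$. Then $T(t)=Y_1(t)-tY_0(t)$ is the derivative of $P$ in the vertical direction $(0,\bar E(t))$, applied to $E(t)$. Differentiating $R(E_s,\dot\gamma_s)\dot\gamma_s=0$ in this direction, and using the Bianchi identity, we find
\[
0=\mathcal J_{\dot\gamma}T+R(E,\bar E)\dot\gamma+R(E,\dot\gamma)\bar E=\mathcal J_{\dot\gamma}T+3\rho.
\]
In particular, $\rho\perp P_{\dot\gamma}$, so $Y_0'=\rho$ and $Y_1'=t\rho$. Therefore,
\[
T'=-Y_0,\qquad 3\,T''=\mathcal J_{\dot\gamma}T,\qquad \big(|T|^2\big)''=2|T'|^2+\tfrac23\langle\mathcal J_{\dot\gamma}T,T\rangle\geq0.
\]
Sum $|T|^2$ as $E$ and $\bar E$ run over an orthonormal basis of $P$. The result is a continuous function on $\Reg$ that is convex along orbits of the geodesic flow, hence constant on orbits that are recurrent in both directions. On such an orbit, $T'=0$ and $\mathcal J_{\dot\gamma}T=0$. So $T$ is a parallel Jacobi field orthogonal to $P_{\dot\gamma}$, and $T=Y_0=0$. By Poincar\'e recurrence and continuity, this holds on all of $\Reg$.

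Thus, $P$ has zero derivative in the vertical and horizontal directions tangent to $P$. The vertical part gives $P_w=P_v$ for $w$ in a neighborhood $O$ of $v$ in $P_v$. For $w\in O$ and $t>0$, the restriction of $\dd(\exp_p)_{tw}$ to $P_v$ is parallel translation along $\gamma_w$. So $\exp_p$ is an isometric immersion on the cone over $O$, with tangent spaces $P_{\dot\gamma_w(t)}$. It is totally geodesic, because $Y_0=Y_1=0$.

This cone contains a ball of radius $\varepsilon t$ around $tv$, for some $\varepsilon>0$. Hence, the ball of radius $\varepsilon t$ in $P_{\dot\gamma(t)}$ exponentiates isometrically and totally geodesically. If $v$ is recurrent, letting $t\to\infty$ along return times shows that $P_v$ is tangent to a flat. Recurrent vectors are dense, so the same holds for all $v\in\Reg$.
\end{proof}

\subsection{Deformations of flats}
Let $v\in\Reg$ have rank $m$, and set $r=n-m$. We parametrize $F=F_v$ by means of an orthonormal basis of $P_v$. Varying $v$ in $\Reg$, and taking normal components of the resulting variations of $F_v$, defines a linear map from $T_vTM$ onto a space $V=V_v$ of Jacobi sections. Vectors tangent to $F$ and close to $v$ have the same flat, so this map vanishes on $T_v(TF)$. Moreover, $\xi(0)$ and $\nabla_v\xi(0)$ are the normal components of the horizontal and vertical parts of the variation of $v$. It follows that
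\begin{equation}\label{eq:eval}
V\to\nu_0\oplus\nu_0,\qquad \xi\mapsto\big(\xi(0),\nabla_v\xi(0)\big),
\end{equation}
is an isomorphism. So $\dim V=2r$, and $\omega_v^0$ is nondegenerate on $V$.

The space $V_v$ and the forms $\omega^q_x$ depend smoothly on $v$ and on the basis of $P_v$. If $w$ is tangent to $F$ and either close to $v$ or on its orbit, then $V_w=V_v$, up to the Euclidean motion that relates the two parametrizations. Finally, note that
\[
\Lambda_q:=\{\xi\in V:\xi(q)=0\}
\]
is isotropic for $\omega_x^q$, for every $x$.

\subsection{Translation invariance}
By parallel translation, the geodesic flow lifts to the bundle of orthonormal bases of $P_v$ whose first element is a unit vector $v\in\Reg$. This flow preserves the finite measure given by the Liouville and Haar measures.

\begin{definition}
A vector $v\in\Reg$ is \emph{returning} if one, and hence every, such basis over $v/|v|$ returns to each of its neighborhoods for a set of times $t>0$ with positive lower density. It is \emph{generic} if almost every $w\in P_v$ near $v$ is returning.
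\end{definition}

Almost every vector in $\Reg$ is returning, by the ergodic theorem. The planes $P_v$ locally foliate $\Reg$, so almost every vector in $\Reg$ is generic, by Fubini's theorem. The next proof uses the recurrence argument behind the Borel density theorem, cf.\ \cite{furstenberg,zimmer}.

\begin{proposition}\label{prop:gauge}
If $v$ is generic, there is a unipotent algebraic subgroup $\mathsf U$ of $\GL(V)\times\R^m$ that projects onto $\R^m$, such that
\begin{equation}\label{eq:stab}
\omega_x^{q+a}(g\xi,g\eta)=\omega^q_x(\xi,\eta)\quad\text{for all }(g,a)\in\mathsf U,\ \ q,x\in\R^m,\ \ \xi,\eta\in V.
\end{equation}
\end{proposition}

\begin{proof}
The family $\omega=(\omega_x^q)$ belongs to the finite-dimensional space of maps $\R^m\times\R^m\to\wedge^2V^*$ that are affine in $q$ and linear in $x$. The real algebraic group $\GL(V)\times\R^m$ acts algebraically on this space. The stabilizer $\mathsf G$ of $\omega$ consists of the pairs $(g,a)$ that satisfy \eqref{eq:stab}.

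Let $w\in P_v$ be returning and close to $v$. Flowing a basis of $P_w$ translates the parametrization of $F$ in the direction $w$, and does not change $V$. Since $\omega$ depends continuously on the basis, there are $t_j\to\infty$ and $g_j\in\GL(V)$ with $(g_j,t_jw)\cdot\omega\to\omega$. Orbits of real algebraic groups are locally closed \cite[\S3.1]{zimmer}, so the orbit of $\omega$ under $\GL(V)\times\R w$ is homeomorphic to the quotient by the stabilizer. Hence, $\mathsf G$ contains elements $(g,tw)$ with $t\neq0$. The set of $t$ that occur is a semialgebraic subgroup of $\R$, so it is all of $\R$.

Such vectors $w$ span $\R^m$, so $\mathsf G$ projects onto $\R^m$. An algebraic homomorphism to $\R^m$ is trivial on reductive subgroups. By the Levi decomposition, the unipotent radical $\mathsf U$ of $\mathsf G$ also projects onto $\R^m$.
\end{proof}

For generic $v$, we fix a smooth map $u\colon\R^m\to\GL(V)$ with $(u(q),q)\in\mathsf U$, for instance by exponentiating a linear section. We write
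\[
\omega_x=\omega_x^0,\qquad \Phi(x)=\Pf(\omega_x),\qquad \Lambda(q)=u(q)^{-1}\Lambda_q .
\]
Then $\Phi$ is a nonzero homogeneous polynomial of degree $r$. As $\det u(q)=1$, we have $\Pf(\omega^q_x)=\Phi(x)$ for all $q$. If $\Phi(x)\neq0$, the map $\xi\mapsto(\xi(q),\nabla_x\xi(q))$ is injective, hence an isomorphism onto $\nu_q\oplus\nu_q$. So $\Lambda(q)$ is a smooth family of $r$-dimensional subspaces that are isotropic for \emph{all} the forms $\omega_x$.

For $x\neq0$, let $\mathsf U_x$ be the unipotent group of all $g$ such that $(g,tx)\in\mathsf U$ for some $t$. It preserves $\omega_x$, because $\omega^{tx}_x=\omega_x$. Note that
\begin{equation}\label{eq:gt}
\Lambda(q+tx)=g(t)^{-1}u(q)^{-1}\Lambda_{q+tx},\quad\text{where }\ g(t)=u(q)^{-1}u(q+tx)\in\mathsf U_x .
\end{equation}

\section{Mean index and Theorem~\ref{thm:B}}\label{sec:index}

In this section, $v$ is a generic vector of rank $m$, and $F$, $V$, $\Phi$ are as above. The connected components of $\{\Phi\neq0\}\subset\R^m$ are called \emph{chambers}. They are open cones, and there are finitely many of them. We write $N(q,x)=N(\dd F_q(x))$.

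\subsection{Winding functions}
If $\Phi(x)\neq0$, choose a complex structure compatible with $\omega_x$. Let $h_x(q)$ be the winding of $\Lambda(\cdot)$ in $(V,\omega_x)$ along any path from $0$ to $q$. By (M1), another choice of complex structure changes $h_x$ by a bounded function.

\begin{lemma}\label{lem:winding}
There is a constant $c_n$, depending only on $n$, such that
\begin{equation}\label{eq:hN}
\big|h_x(q+x)-h_x(q)-N(q,x)\big|\leq c_n
\end{equation}
whenever $\Phi(x)\neq0$. If $x$ and $x'$ are in the same chamber, then $h_x-h_{x'}$ is bounded.
\end{lemma}

\begin{proof}
A unipotent group of symplectic maps preserves a Lagrangian: it fixes a vector $\xi\neq0$, and one proceeds by induction on $\xi^\perp/\R\xi$. So, by \eqref{eq:gt} and (M1), the winding of $\Lambda(q+tx)$, $t\in[0,1]$, agrees with that of $\Lambda_{q+tx}$ in $(V,\omega^q_x)$, up to an error bounded in terms of $n$. Restriction to the line $q+\R x$ identifies $(V,\omega_x^q)$ with the space of Jacobi fields normal to $F$ along this line. Jacobi fields tangent to $F$ give no conjugate points, so \eqref{eq:hN} follows from (M2).

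Next, join $x$ to $x'$ by a path $x_s$ in their chamber, and choose compatible complex structures and unitary bases continuously in $s$. Let $\mathcal L$ be the compact set of $r$-dimensional subspaces that are isotropic for all $\omega_y$. For $\Lambda\in\mathcal L$, let $\delta(\Lambda)$ be the total change of $\frac1{2\pi}\arg\det^2$ at the fixed subspace $\Lambda$, as $s$ varies. Then $\delta$ is continuous on $\mathcal L$, hence bounded, and $h_{x'}(q)-h_x(q)=\delta(\Lambda(q))-\delta(\Lambda(0))$.
\end{proof}

\subsection{Mean index}
Let $\mean$ be a weak-$*$ limit point, as $R\to\infty$, of the averages over balls of radius $R$ centered at $0\in\R^m$. This is a translation invariant mean on $L^\infty(\R^m)$. Set $\bar N(y)=\mean\big(N(\cdot,y)\big)$, and
\[
\ell_x(y)=\mean\big(h_x(\cdot+y)-h_x(\cdot)\big).
\]
If $y$ is in the chamber of $x$, the function being averaged is bounded, by Lemma~\ref{lem:winding} and (N3). Such vectors $y$ generate $\R^m$ as a group, so $\ell_x$ is defined and additive on $\R^m$. By Lemma~\ref{lem:winding}, it only depends on the chamber of $x$, and
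\begin{equation}\label{eq:ellN}
|\ell_x(y)-\bar N(y)|\leq c_n\quad\text{for all $y$ in the chamber of $x$.}
\end{equation}
In particular, $\ell_x$ is bounded on an open set, hence linear.

\begin{lemma}\label{lem:mean}
The \emph{mean index} $I(y)=\lim_{t\to\infty}\bar N(ty)/t$ exists for all $y\in\R^m$. It is continuous, even, and nonnegative, and it coincides with $\ell_x$ on the chamber of $x$.
\end{lemma}

\begin{proof}
Fix $y_0$ and $t>0$. If $y$ lies in a chamber and is sufficiently close to $y_0$, then $|\bar N(ty)-\bar N(ty_0)|\leq n$. This follows from (N2) and the compactness of $M$. By \eqref{eq:ellN},
\[
\big|\ell_y(y)-\bar N(ty_0)/t\big|\leq(c_n+n)/t .
\]
As $t$ is arbitrary, the limits of $\ell_y(y)$ as $y\to y_0$, and of $\bar N(ty_0)/t$ as $t\to\infty$, both exist and are equal. Since the chambers are dense, $I$ is continuous. It is even by (N1).
\end{proof}

Let $\mathcal H$ be the set of linear hyperplanes of $\R^m$ on which $\Phi$ vanishes identically. We call them \emph{walls}. Each wall gives a linear factor of $\Phi$, so $|\mathcal H|\leq r$.

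\begin{proposition}\label{prop:walls}
The function $I$ is linear on each connected component of the complement of the walls. It vanishes on the intersection $Y$ of all walls, and $\dim Y\geq2m-n$.
\end{proposition}

\begin{proof}
Consider the arrangement formed by the walls and by the hyperplanes $\{\ell_x=\ell_{x'}\}$, for $\ell_x\neq\ell_{x'}$. By continuity, $I$ agrees with a single $\ell_x$ on each open cell of this arrangement. Suppose that two cells share a facet that does not lie in a wall. This facet contains a point where $\Phi\neq0$, near which $I$ is linear, so the two linear functions are equal. Any two cells that are not separated by a wall can be joined through such facets, which proves the first claim.

Let $y\in Y$, and let $x$ lie on no wall. Then $t\mapsto I(x+ty)$ is affine and nonnegative on $\R$, hence constant. Dividing by $t$ and letting $t\to\infty$ gives $I(y)=0$. Finally, $\dim Y\geq m-r=2m-n$.
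\end{proof}

\begin{lemma}\label{lem:ric}
If $y\in P_v$ and $\Ric(y,y)>0$, then $I(y)>0$.
\end{lemma}

\begin{proof}
For large $T$, the segment $\gamma_y|_{[-T,T]}$ has positive index. To see this, trace the index form on parallel fields multiplied by $1-|t|/T$, and use $\Ric\geq0$. The same holds for all vectors in a neighborhood $O$ of $y$ in $TM$. Let $S=\{q:\dd F_q(y)\in O\}$. If $w\in P_v$ is returning and close to $v$, then $tw\in S$ for a set of $t>0$ with positive lower density. By Fatou's lemma in polar coordinates, $\delta=\mean(1_S)>0$. From (N1),
\[
N(q,2jTy)\geq\sum_{i=1}^j1_S\big(q+(2i-1)Ty\big).
\]
Hence $\bar N(2jTy)\geq j\delta$ for all $j$, and $I(y)>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
By Proposition~\ref{prop:flats}, every regular vector is tangent to a $k$-flat. Since $\Reg$ is dense and $M$ is compact, so is every vector. If $v$ is generic, then $m\geq k$. By Proposition~\ref{prop:walls} and Lemma~\ref{lem:ric}, the kernel of $\Ric$ at the foot point of $v$ has dimension at least $2m-n\geq2k-n$. These foot points are dense, and $\dim\ker\Ric$ is upper semicontinuous.
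\end{proof}

\begin{remark}\label{rem:uniform}
If $\Ric>0$, then (N3) gives
\begin{equation}\label{eq:uniform}
c|y|\leq I(y)\leq C|y|,
\end{equation}
with positive constants that depend only on $M$. So the walls intersect trivially, and $m\leq|\mathcal H|\leq n-m$. In particular, every regular vector has rank at most $n/2$.
\end{remark}

\section{Structure of manifolds with maximal rank}\label{sec:maximal}

In this section and the next, we assume that $\Ric>0$, that $n=2k\geq4$, and that $\rk M=k$. By Remark~\ref{rem:uniform}, $\Reg$ is precisely the set of vectors of rank $k$.

\subsection{Split systems}
The following describes how the flats of $M$ can be deformed.

\begin{definition}\label{def:split}
A \emph{split system} on a $k$-flat is a $2k$-dimensional space $V$ of Jacobi sections for which there is a basis $x_1,\dots,x_k$ of $\R^k$ with the following properties:
\begin{enumerate}
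\item[(i)] each form $\omega^q_{x_i}$ has rank at most $2$, for all $q$;
\item[(ii)] for $z=x_1+\dots+x_k$, the Pfaffian of $\omega^q_z$ is nonzero and independent of $q$.
\end{enumerate}
We denote the dual basis by $\alpha_1,\dots,\alpha_k$, and call the lines $\R x_i$ the \emph{axes}.
\end{definition}

In this case, $\Pf(\omega^q_y)$ is a nonzero constant multiple of $\alpha_1(y)\cdots\alpha_k(y)$, so $V$ determines the axes up to order.

\begin{proposition}\label{prop:split}
For every $v\in\Reg$, the space $V_v$ is a split system.
\end{proposition}

\begin{proof}
Assume first that $v$ is generic. By Remark~\ref{rem:uniform}, $\Phi$ is a multiple of a product of $k$ independent linear forms $\alpha_i$. Let $x_i$ be the dual basis. The function $I$ is even, continuous, and linear on each orthant, so $I=\sum_iI(x_i)|\alpha_i|$. We rescale the $\alpha_i$ so that
\begin{equation}\label{eq:I}
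I=\textstyle\sum_i|\alpha_i|,\qquad\text{that is,}\qquad\ell_x=\sum_i\sgn(\alpha_i(x))\,\alpha_i .
\end{equation}

Let $z=\sum_ix_i$ and $z'=\sum_i\mu_ix_i$, where the $\mu_i$ are distinct. The vector $y_i=z'-\mu_iz$ lies on the wall $\ker\alpha_i$ and on no other. The operator $A=\omega_z^{-1}\omega_{z'}$ has eigenvalues $\mu_i$, each with algebraic multiplicity $2$. Its eigenspaces $W_i=\ker\omega_{y_i}$ have even dimension. Therefore $\dim W_i=2$, and $V=\bigoplus_iW_i$ is an orthogonal splitting for both $\omega_z$ and $\omega_{z'}$. The subspace $\Lambda(q)$ is Lagrangian for $\omega_z$ and isotropic for $\omega_{z'}$, hence invariant under $A$. So $\Lambda(q)=\bigoplus_iL_i(q)$ for certain lines $L_i(q)\subset W_i$.

Let $\theta_i(q)$ be the winding of $L_i(\cdot)$ in $(W_i,\omega_z)$ from $0$ to $q$. If $x\in\spn\{z,z'\}$, then $\omega_x=\alpha_i(x)\,\omega_z$ on $W_i$. So if $x$ is also off the walls, then $h_x=\sum_i\sgn(\alpha_i(x))\,\theta_i$, up to a bounded function. Taking $x^\pm=y_i\pm\varepsilon z$, we see that
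\begin{equation}\label{eq:theta}
\theta_i-\tfrac12\big(h_{x^+}-h_{x^-}\big)\quad\text{is bounded.}
\end{equation}
By \eqref{eq:I}, the mean of $\theta_i(\cdot+y)-\theta_i(\cdot)$ is $\alpha_i(y)$. In particular, $\theta_i$ is unbounded.

We claim that
\begin{equation}\label{eq:onevar}
\theta_i(q)-\theta_i\big(\alpha_i(q)\,x_i\big)\quad\text{is bounded.}
\end{equation}
Write $y=y_i$. A section $\xi$ in the line $u(q)L_i(q)=\Lambda_q\cap\ker\omega^q_y$ has $\xi(q)=0$. It also has $\nabla_y\xi(q)=0$, because evaluation $V\to\nu_q$ is onto. So $\xi$ vanishes along $q+\R y$. As $\omega^{q+ty}_y=\omega^q_y$, the line $u(q+ty)L_i(q+ty)$ does not depend on $t$. In the notation of \eqref{eq:gt}, this means that $L_i(q+ty)=g(t)^{-1}L_i(q)$. The unipotent group $\mathsf U_y$ preserves $W_i$ and fixes a line in it. Hence, $\theta_i$ varies by at most $1$ along any line parallel to $y_i$.

If the $\mu_j$ are slightly perturbed, then $y_i$ sweeps out an open subset of $\ker\alpha_i$. Meanwhile, $\theta_i$ only changes by a bounded function, by \eqref{eq:theta} and Lemma~\ref{lem:winding}. So $\ker\alpha_i$ has a basis of directions along which $\theta_i$ has uniformly bounded oscillation. This proves \eqref{eq:onevar}.

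Now let $i\neq j$. By \eqref{eq:onevar}, the functions $s\mapsto\theta_i(sx_i)$ and $s\mapsto\theta_j(sx_j)$ are unbounded. Moreover, there is a rectangle in $\spn\{x_i,x_j\}$ such that all values of $\theta_i$ on one side exceed all its values on the opposite side by more than $1$, and likewise for $\theta_j$ on the other two sides. By the Poincar\'e--Miranda theorem, the image of $(\theta_i,\theta_j)$ contains a unit square. Thus, \emph{every} pair of lines in $W_i$ and $W_j$ occurs as $(L_i(q),L_j(q))$ for some $q$. Since $\Lambda(q)$ is isotropic for all $\omega_y$, we conclude that $\omega_y(W_i,W_j)=0$ for all $y\in\R^k$.

Hence, $\omega_y=\bigoplus_i\beta_i(y)\,\omega_z|_{W_i}$ for certain linear forms $\beta_i$. These are factors of $\Phi$ with $\beta_i(y_i)=0$ and $\beta_i(z)=1$, so $\beta_i=\alpha_i$. Therefore, $\omega_{x_i}$ has rank $2$. By \eqref{eq:stab}, $V$ is a split system.

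An arbitrary $v\in\Reg$ is a limit of generic vectors. By \eqref{eq:uniform} and \eqref{eq:I}, a subsequence of the corresponding bases $(\alpha_i)$ converges to a basis. Property (i) passes to the limit, and so does the identity $\Pf(\omega_y^q)=\text{const}\cdot\prod_i\alpha_i(y)$. The limiting constant is nonzero, since $\omega^0_v$ is nondegenerate. This gives (ii).
\end{proof}

\subsection{Ranks of vectors in a flat}
A split system determines the rank of every vector tangent to its flat.

\begin{lemma}\label{lem:rank}
Let $V$ be a split system on a $k$-flat $F$, and let $q\in\R^k$. There is a basis $\zeta_1,\dots,\zeta_k$ of $\Lambda_q$ such that $\zeta_i$ vanishes on the hyperplane $q+\ker\alpha_i$, and the vectors $e_i=\nabla_{x_i}\zeta_i(q)$ form a basis of $\nu_q$. For every nonzero vector $y$ tangent to $F$ at $q$,
\[
P_y=T_qF\oplus\spn\{e_i:\alpha_i(y)=0\}.
\]
In particular, $y$ has rank $k$ if and only if all $\alpha_i(y)\neq0$, and it has rank $n-1$ if and only if it lies on an axis.
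\end{lemma}

\begin{proof}
By Definition~\ref{def:split}, the operators $\Pi_i(q)=(\omega^q_z)^{-1}\omega^q_{x_i}$ are complementary projections of rank $2$, and they are polynomial in $q$. Also, $\xi\mapsto(\xi(q),\nabla_z\xi(q))$ is an isomorphism onto $\nu_q\oplus\nu_q$. So $\Lambda_q$ is Lagrangian for $\omega^q_z$ and invariant under each $\Pi_i(q)$. It is therefore the sum of the lines $\Lambda_q^i=\Pi_i(q)\Lambda_q$. Let $\zeta_i$ span $\Lambda^i_q$.

If $y\in\ker\alpha_i$, then $\omega^q_y(\zeta_i,\cdot)=0$, so $\nabla_y\zeta_i(q)=0$. Hence, $\zeta_i$ vanishes on $q+\ker\alpha_i$. It follows that $\zeta_i$ spans $\Lambda^i_{q'}$ at every point $q'$ of this hyperplane. In other words, $\Lambda^i_q$ only depends on $\alpha_i(q)$. The vectors $e_i=\nabla_z\zeta_i(q)$ form a basis of $\nu_q$.

Consider $e_i=\nabla_{x_i}\zeta_i$ along the line $q+\R y$, with $y\in\ker\alpha_i$. It is the derivative of a family of Jacobi fields along parallel lines, taken at a member of the family that vanishes identically. So it is a Jacobi field. At zeros of $\zeta_i$, the vectors $\nabla_y\nabla_{x_i}\zeta_i$ and $\nabla_{x_i}\nabla_y\zeta_i$ are equal, and their sum is zero by the polarized Jacobi equation. So $e_i$ is parallel, which proves the inclusion $\supset$.

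We claim that there is no nonzero polynomial map $s\mapsto\xi(s)\in V$ with $\xi(s)\in\Lambda^i_{sx_i}$ for all $s$. Along the line $\R x_i$, the Jacobi operator vanishes on the parallel hyperplane field $TF\oplus\spn\{e_j:j\neq i\}$. Let $\mathbf n$ be its unit normal. For $\xi\in V$, the function $f_\xi=\langle\xi,\mathbf n\rangle$ solves $f''+\Ric(x_i,x_i)f=0$. If $0\neq\xi\in\Lambda^i_{sx_i}$, then $f_\xi(s)=0$ and $f_\xi'(s)\neq0$. So $f_\xi(0)=0$ if and only if $s$ belongs to the zero set $S$ of the nontrivial solutions that vanish at $0$. This set is discrete, and it is infinite because $\Ric$ has a positive lower bound. If $\xi(s)$ were as above, the polynomial $s\mapsto f_{\xi(s)}(0)$ would vanish on $S$, hence identically. Then $S$ would contain every $s$ with $\xi(s)\neq0$, a contradiction.

Now let $Z=\{i:\alpha_i(y)=0\}$, and let $D$ be the space of parallel Jacobi fields along $\tau\mapsto q+\tau y$ that are normal to $F$. Suppose that $\dim D>|Z|$. Restricting sections to this line maps $V$ to the $2k$-dimensional space of Jacobi fields normal to $F$. The kernel is $\bigoplus_{i\in Z}\Lambda_q^i$, so the image has codimension $|Z|$.

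For $E\in D$, the condition that $\tau\mapsto(\tau-t)E(\tau)$ lie in this image consists of $|Z|$ linear equations, whose coefficients are affine in $t$. So it has a nonzero solution $E_t$ that is polynomial in $t$. Lift the corresponding Jacobi fields to a polynomial map $t\mapsto\xi(t)\in V$. Then $\xi(t)\in\Lambda_{q+ty}$, and $\Pi_i(q+ty)\xi(t)\in\Lambda^i_{q+ty}$ is polynomial in $t$. By the claim, it vanishes for $i\notin Z$. Thus, $\xi(t)$ restricts to zero on the line for all $t$, contradicting $E_t\not\equiv0$.
\end{proof}

\subsection{Plane fields}
Given a splitting $TM=\Delta_1\oplus\dots\oplus\Delta_k$ over an open set, not necessarily orthogonal, we denote its projections by $\pi_i$. The next proof uses the classical principle that a congruence of order one has no focal hypersurface.

\begin{proposition}\label{prop:local}
Let $v\in\Reg$. Near the foot point of $v$, there is a smooth splitting $TM=\Delta_1\oplus\dots\oplus\Delta_k$ into $2$-planes such that, for $w$ near $v$, the axes of $P_w$ are the lines $\R\,\pi_iw$. Moreover,
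\begin{equation}\label{eq:killing}
(\nabla_w\pi_i)\,w=0\quad\text{for all vectors $w$ and all $i$.}
\end{equation}
\end{proposition}

\begin{proof}
Fix $p$ near the foot point of $v$. The planes $P_w$, for $w\in T_pM$ near $v$, form a $k$-dimensional submanifold $\mathcal A$ of the Grassmannian. Its tangent space at $P$ is $\{\nabla\xi(0):\xi\in\Lambda_0\}$. The axes depend smoothly on $P$ and $p$, since the Pfaffian has simple linear factors. Choose smooth vectors $x_i(P)$ that span them. By Lemma~\ref{lem:rank}, the lines $\R\zeta_j$ define a frame $X_1,\dots,X_k$ on $\mathcal A$ such that
\[
X_jx_i=\delta_{ij}\,e_j+\textstyle\sum_lb_{ji}^l\,x_l
\]
for certain functions $b_{ji}^l$.

Consider $\Psi\colon\mathcal A\times\R^k\to T_pM$, given by $\Psi(P,a)=\sum_ia_ix_i(P)$. If all $a_i\neq0$, then $P=P_{\Psi(P,a)}$ by Lemma~\ref{lem:rank}. So $\Psi$ is injective on this set. Its Jacobian determinant is $a_1\cdots a_k$ times a nowhere vanishing function. At a point where only $a_j$ vanishes, $\ker\dd\Psi$ is spanned by
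\[
X_j-\textstyle\sum_{i,l}a_i\,b_{ji}^l\,\partial_{a_l}.
\]
If this vector were transverse to $\{a_j=0\}$, then $\Psi$ would have a fold singularity \cite[Ch.~III, \S4]{gogu}, and would be two-to-one at nearby points with all $a_i\neq0$. Therefore, $b^j_{ji}=0$ for $i\neq j$.

This means that $\spn\{x_i:i\neq j\}$ is constant along integral curves of $X_j$. By Lemma~\ref{lem:rank}, the vectors of rank $n-1$ in this subspace are those on the lines $\R x_i$, $i\neq j$. So these lines are also constant along $X_j$. Consequently, $P\mapsto\R x_i(P)$ has rank one, and there are local coordinates $s_1,\dots,s_k$ on $\mathcal A$ and curves $c_i$ in $T_pM$ such that the axes of $P$ are the lines $\R\,c_i(s_i)$. The vectors $c_1,c_1',\dots,c_k,c_k'$ form a basis of $T_pM$.

Fix $j$ and $s_j$. The hyperplane $P_{c_j(s_j)}$ contains all planes in $\mathcal A$ with this value of $s_j$. So it contains the curves $c_i$, $i\neq j$, along with all their derivatives. It must then be spanned by $c_j$ and the vectors $c_i,c_i'$, with $i\neq j$. Hence, $c_i''$ has no component along $c_j'$ for $j\neq i$, and
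\[
c_i''=f\,c_i+g\,c_i'+\textstyle\sum_{j\neq i}d_j\,c_j ,
\]
where the coefficients are functions of $s_1,\dots,s_k$. Differentiating with respect to $s_j$, and taking the coefficient of $c_j'$, gives $d_j=0$. So $c_i$ lies in a fixed plane $\Delta_i(p)=\spn\{x_i,X_ix_i\}$, which depends smoothly on $p$.

If $w$ is near $v$, then $\pi_iw$ is the component of $w$ along the $i$th axis of $P_w$, and it is nonzero. The axes are parallel along $F_w$, so $\pi_i\dot\gamma_w$ is parallel. This proves \eqref{eq:killing} for an open set of vectors $w$ at each point. Since \eqref{eq:killing} is quadratic in $w$, it holds for all $w$.
\end{proof}

Given such a splitting, we say that a $k$-plane is \emph{adapted} if it is the sum of one line in each $\Delta_i$. So far, we only know that the adapted planes close to $P_v$ are tangent to flats.

\begin{proposition}\label{prop:global}
If $M$ is simply connected, there is a global splitting of $TM$ into $2$-planes $\Delta_i$ that satisfies \eqref{eq:killing}, and every adapted plane is tangent to a flat.
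\end{proposition}

\begin{proof}
Let $v\in\Reg$, and let $B$ be a convex ball around its foot point on which the splitting of Proposition~\ref{prop:local} is defined. Let $\mathcal Y$ be the connected manifold of adapted planes over $B$. Let $\mathcal Y_0\subset\mathcal Y$ be the interior of the set of planes of the form $P_w$, with $w\in\Reg$. Then $P_v\in\mathcal Y_0$. We show that $\mathcal Y_0$ is closed.

Every $\sigma$ in the closure of $\mathcal Y_0$ is tangent to a flat. Choose a basis $y_i\in\Delta_i$ of $\sigma$, and let $z=\sum_iy_i$. Let $V(\sigma)$ consist of the normal components of the variation fields of
\[
\R^k\ni a\mapsto\exp_{p(s)}\big(\textstyle\sum_ia_iy_i(s)\big),\qquad y_i(s)\in\Delta_i(p(s)),\quad y_i(0)=y_i .
\]
This space is the image of $T_\sigma\mathcal Y$ under a linear map that depends continuously on $\sigma$. The evaluation $\xi\mapsto(\xi(0),\nabla_z\xi(0))$ maps $V(\sigma)$ onto $\nu_0\oplus\nu_0$. Moreover, varying only $y_i$ gives a nonzero section $\zeta_i$ with $\zeta_i(0)=0$ and $\nabla_{y_j}\zeta_i(0)=0$ for $j\neq i$.

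Suppose that $\sigma\in\mathcal Y_0$, and choose $w\in\sigma\cap\Reg$ with all $\pi_iw\neq0$. Each vector $w'$ near $w$ lies in an adapted plane near $\sigma$. This plane is tangent to a flat, so it equals $P_{w'}$. Hence, $V(\sigma)=V_w$ is a split system. Its Pfaffian vanishes on $\spn\{y_j:j\neq i\}$, because of $\zeta_i$. So its axes are the lines $\R y_i$.

Now let $\sigma$ be a limit of planes in $\mathcal Y_0$. Then $\dim V(\sigma)\leq2k$, so the above evaluation is an isomorphism, and $V(\sigma)$ is a limit of split systems. As $\omega^0_z$ is nondegenerate, $V(\sigma)$ is itself a split system, with axes $\R y_i$. By Lemma~\ref{lem:rank}, $z\in\Reg$ and $P_z=\sigma$. Applying Proposition~\ref{prop:local} to $z$ gives a second splitting, with projections $\tilde\pi_i$, on a convex ball $\tilde B\subset B$.

The vectors $w$ near $z$ for which $\spn\{\pi_iw\}\in\mathcal Y_0$ form a nonempty open set. For these vectors, both $\R\pi_iw$ and $\R\tilde\pi_iw$ are the axes of $P_w$. After renumbering, we get $\pi_i=\tilde\pi_i$ on a nonempty open subset $O\subset\tilde B$. By \eqref{eq:killing}, $\pi_i\dot\gamma=\tilde\pi_i\dot\gamma$ along all geodesics in $\tilde B$ that meet $O$. The velocities of these geodesics fill an open set in each tangent space, so $\pi_i=\tilde\pi_i$ on $\tilde B$. It follows that $\sigma\in\mathcal Y_0$. Thus, $\mathcal Y_0=\mathcal Y$.

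In particular, every geodesic issuing from the center of $B$ lies in a flat that carries a split system. These flats cover $M$. By Lemma~\ref{lem:rank}, every point of $M$ is therefore the foot point of a regular vector, so the above discussion applies near every point. By the same lemma, the nonzero vectors in $\Delta_1\cup\dots\cup\Delta_k$ are precisely those of rank $n-1$. Hence, the local splittings agree on overlaps up to order. They define a global splitting, because $M$ is simply connected.
\end{proof}

\section{Proof of Theorem~\ref{thm:A}}\label{sec:proofA}

We keep the assumptions of Section~\ref{sec:maximal}, and we suppose that $M$ is simply connected. To recover the metric from the plane fields $\Delta_i$, we need the following.

\begin{lemma}\label{lem:integrable}
Fix $i$, and let $\Delta=\Delta_i$ and $\Delta'=\bigoplus_{j\neq i}\Delta_j$. Then $\Delta^\perp$ is integrable, and the pairing $\langle\cdot,\cdot\rangle\colon\Delta\times\Delta'\to\R$ has rank at most $1$ at every point.
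\end{lemma}

\begin{proof}
Write $\pi=\pi_i$ and $\pi'=1-\pi$. In this proof, $x,x',x''$ denote sections of $\Delta'$, and $y,y'$ denote sections of $\Delta$. By \eqref{eq:killing}, $\nabla\pi$ is skew-symmetric. In particular,
\[
\pi'\nabla_xy=(\nabla_x\pi)y=-(\nabla_y\pi)x=\pi\nabla_yx ,
\]
so both sides vanish. That is, $\nabla_xy\in\Delta$ and $\nabla_yx\in\Delta'$. Moreover, the tensors
\[
\tau(y,y')=\pi'\nabla_yy'\qquad\text{and}\qquad\tau'(x,x')=\pi\nabla_xx'
\]
are skew-symmetric. As $\dim\Delta=2$, the image of $\tau$ at a given point is spanned by a single vector $Z\in\Delta'$, possibly zero. From the definition of $R$, we obtain
\begin{equation}\label{eq:codazzi}
\pi'R(x,x')y=-\pi'\nabla_{[x,x']}y=2\,\tau\big(y,\tau'(x,x')\big)\in\R Z .
\end{equation}

Any $x$ and $y$ lie in a common adapted plane, so $R(y,x)x=0$ and $R(x,y)y=0$. Thus, $R(y,x'',x,x')$ is totally skew-symmetric in $x'',x,x'$, and it vanishes by the Bianchi identity. The same argument applies with $\Delta$ and $\Delta'$ interchanged. Therefore,
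\begin{equation}\label{eq:perp}
R(x,x')y\in\Delta'^\perp\qquad\text{and}\qquad R(y,y')x\in\Delta^\perp .
\end{equation}

We claim that, on a dense subset of $M$,
\begin{equation}\label{eq:rankone}
\pi'(\Delta'^\perp)\subset\R Z .
\end{equation}
Suppose that $R(x,x')|_\Delta\neq0$ at a point. The planes $\Delta'^\perp$ and $\Delta$ are dually paired by the metric, so the skew-symmetric form $R(x,x',\cdot,\cdot)$ on $\Delta$ is nonzero, hence nondegenerate. Thus, $R(x,x')$ maps $\Delta$ onto $\Delta'^\perp$, and \eqref{eq:rankone} follows from \eqref{eq:codazzi}.

It remains to consider an open set on which $R(x,x')y=0$ identically. There, also $R(y,y')x=0$, by \eqref{eq:perp} and the symmetries of $R$. By \eqref{eq:codazzi}, either $\tau$ or $\tau'$ vanishes at each point. After passing to a smaller open set, we may assume that one of them vanishes identically.

If $\tau'=0$, then $\Delta'$ is parallel, so $R(x,x')$ vanishes on $\Delta'^\perp$, as well as on $\Delta$. For $b\in\Delta'^\perp$, it then vanishes on $\pi'b=b-\pi b$. Since $\pi'b$ is tangent to the local factor $\Delta'$, this gives $\Ric(\pi'b,\pi'b)=0$, so $\pi'b=0$. If $\tau=0$, the same argument gives $\pi(\Delta^\perp)=0$. In both cases $\Delta\perp\Delta'$, and \eqref{eq:rankone} holds. This proves the claim.

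Both assertions of the lemma are closed pointwise conditions, so it suffices to check them where \eqref{eq:rankone} holds. Write $\pi'b=\vartheta(b)Z$ for $b\in\Delta'^\perp$, with $\vartheta$ linear. Then
\[
\langle\pi b,x\rangle=-\langle\pi'b,x\rangle=-\vartheta(b)\langle Z,x\rangle .
\]
Since $\pi$ maps $\Delta'^\perp$ onto $\Delta$, the pairing has rank at most $1$. Next, for $a\in\Delta^\perp$ and $b\in\Delta'^\perp$, we have
\[
\langle\pi a,b\rangle=\langle a,b\rangle=\langle a,\pi'b\rangle=\vartheta(b)\langle a,Z\rangle .
\]
So there is $y_0\in\Delta$ such that $\pi a=\langle a,Z\rangle\,y_0$ for all $a\in\Delta^\perp$. If $a_1$ and $a_2$ are sections of $\Delta^\perp$, then
\[
\langle[a_1,a_2],y\rangle=\langle a_1,\tau(\pi a_2,y)\rangle-\langle a_2,\tau(\pi a_1,y)\rangle .
\]
This vanishes, because $\tau(y_0,y)$ is a multiple of $Z$.
\end{proof}

We also record the metric of the models. Identify \eqref{eq:model} with the slice $\Sigma_1\times\dots\times\Sigma_k\times\{0\}$. The pullback of a covector $\lambda=(\lambda_1,\dots,\lambda_k)$ annihilates the vertical fields, so its component along $\dd t_l$ is $\sum_ia_{il}\lambda_i(K_i)$. Hence,
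\begin{equation}\label{eq:cometric}
|\lambda|^2=\sum_i|\lambda_i|^2_{\Sigma_i}+\sum_{i,j}c_{ij}\,\lambda_i(K_i)\,\lambda_j(K_j),\qquad c_{ij}=\sum_la_{il}a_{jl},
\end{equation}
and every positive definite symmetric matrix $(c_{ij})$ occurs in this way.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The inequality follows from Theorem~\ref{thm:B}. The manifolds \eqref{eq:model} have rank at least $k$, see Proposition~\ref{prop:examples} below. So it remains to consider a manifold with $\rk M=k=n/2$. By Myers' theorem, we may replace $M$ with its universal covering. The case $k=1$ is trivial, so let $k\geq2$.

Identify $TM$ with $T^*M$ using the metric. By Lemma~\ref{lem:integrable}, each $\Delta_i$ is the conormal bundle of a foliation, and $T^*M=\bigoplus_i\Delta_i$. So $M$ has local product charts $U_1\times\dots\times U_k$ in which $\Delta_i=T^*U_i$. For a covector $\lambda=\sum_i\lambda_i$, write
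\[
|\lambda|^2=\sum_iH_i+\sum_{i\neq j}C_{ij},\qquad H_i=|\lambda_i|^2,\quad C_{ij}=\langle\lambda_i,\lambda_j\rangle .
\]
By \eqref{eq:killing}, a geodesic that is somewhere tangent to $\Delta_i$, or to $\Delta_i\oplus\Delta_j$, is everywhere tangent to it. Thus, the orthogonal foliations are Riemannian \cite{reinhart}. This means that $H_i$ is a function on $T^*U_i$, and $C_{ij}$ is a function on $T^*(U_i\times U_j)$.

Therefore, $\sum_iH_i$ is dual to a globally defined metric on $M$ that is locally a product. By the de Rham decomposition theorem, $M=\Sigma_1\times\dots\times\Sigma_k$. Each $\Sigma_i$ is a closed simply connected surface, hence a $2$-sphere, and we endow it for now with the metric dual to $H_i$.

By \eqref{eq:killing}, $H_i$ is constant along geodesics of $M$. In terms of Poisson brackets,
\[
0=\{H_i,|\lambda|^2\}=2\sum_{j\neq i}\{H_i,C_{ij}\}.
\]
The summands are linear in different variables $\lambda_j$, so each of them vanishes. That is, $C_{ij}(\cdot,\lambda_j)$ is a Killing field on $\Sigma_i$ for every $\lambda_j\in T^*\Sigma_j$. By symmetry, $C_{ij}\in\mathfrak k_i\otimes\mathfrak k_j$, where $\mathfrak k_i$ is the space of Killing fields on $\Sigma_i$.

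Recall that two Killing fields on a connected manifold that are collinear at every point are linearly dependent. Fix points $p_j\in\Sigma_j$, for $j\neq i$. By Lemma~\ref{lem:integrable}, the Killing fields $C_{ij}(\cdot,\lambda_j)$, with $j\neq i$ and $\lambda_j\in T^*_{p_j}\Sigma_j$, are collinear at every point of $\Sigma_i$. So they span at most a line in $\mathfrak k_i$. If some $C_{ij}\in\mathfrak k_i\otimes\mathfrak k_j$ had rank at least $2$, this would fail at a point $p_j$ where two of the Killing fields of $\Sigma_j$ involved are independent. Hence, each $C_{ij}$ is decomposable, and its first factor lies in a line that does not depend on $j$. We conclude that
\[
C_{ij}=c_{ij}\,\lambda_i(K_i)\,\lambda_j(K_j),\qquad i\neq j,
\]
for certain $K_i\in\mathfrak k_i$ and constants $c_{ij}=c_{ji}$.

It remains to choose the diagonal entries $c_{ii}$. If $K_i=0$, set $c_{ii}=1$ and $c_{ij}=0$ for $j\neq i$. For the other indices, let $m_i=\max|K_i|^2$. Then $\lambda_i(K_i)^2\leq m_iH_i$, and equality is attained for any prescribed value of $\lambda_i(K_i)$. As $|\lambda|^2$ is positive definite, so is the quadratic form
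\[
\sum_i\frac{t_i^2}{m_i}+\sum_{i\neq j}c_{ij}\,t_it_j .
\]
Choose $c_{ii}$ slightly smaller than $1/m_i$, so that $(c_{ij})$ is still positive definite. Then $H_i-c_{ii}\lambda_i(K_i)^2$ is dual to a $K_i$-invariant Riemannian metric on $\Sigma_i$. With respect to these new metrics, $|\lambda|^2$ has the form \eqref{eq:cometric}.
\end{proof}

\section{Examples and Theorem~\ref{thm:C}}\label{sec:examples}

The first part of the following is a special case of the submersion construction of Spatzier and Strake~\cite{spst}.

\begin{proposition}\label{prop:examples}
Every geodesic of a manifold \eqref{eq:model} lies in a $k$-flat. If this manifold has $\sec\geq0$ and $\Ric>0$, all $K_i$ are nonzero, and $c_{i,i+1}\neq0$ for $1\leq i<k$, then it is irreducible.
\end{proposition}

\begin{proof}
A horizontal lift of the geodesic lies in a $2k$-flat $\gamma_1\times\dots\times\gamma_k\times\R^k$, where $\gamma_i$ is a unit speed geodesic of $\Sigma_i$. The numbers $\kappa_i=\langle\dot\gamma_i,K_i\rangle$ are constant. So the horizontal vectors tangent to this flat are spanned by the $k$ constant fields
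\begin{equation}\label{eq:horizontal}
\dot\gamma_i+\kappa_i\textstyle\sum_la_{il}\,\partial_{t_l},\qquad i=1,\dots,k.
\end{equation}
Hence, the lift lies in a horizontal $k$-flat, which projects to a $k$-flat in the quotient.

As $\dot\gamma_i$ varies, the projections of the vectors \eqref{eq:horizontal} fill a $2$-plane $\Delta_i$ at each point. A vector in $\Delta_i$ lies in a common flat with any vector in $\Delta_j$, $j\neq i$. So its Jacobi operator has rank at most $1$. In a Riemannian product with $\Ric>0$, such a vector must be tangent to one of the factors. Thus, if the manifold were a product, each $\Delta_i$ would be tangent to a factor, and plane fields tangent to different factors would be orthogonal. This is impossible, because the inner product of the $i$th and $j$th vectors in \eqref{eq:horizontal} is $c_{ij}\kappa_i\kappa_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
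Let each $\Sigma_i$ be a round sphere, and let $K_i$ generate a rotation. By O'Neill's formula, \eqref{eq:model} has $\sec\geq0$. If $(c_{ij})$ is sufficiently small, the metric \eqref{eq:cometric} is close to the product metric, so it has $\Ric>0$. Choose such a matrix with all $c_{i,i+1}\neq0$. By Proposition~\ref{prop:examples} and Theorem~\ref{thm:B}, the resulting metric on $(S^2)^k$ is irreducible and has rank $k$. The last statement is the case $n=4$ of Theorem~\ref{thm:A}.
\end{proof}

\begin{remark}
The inequality in Theorem~\ref{thm:A} is also sharp in odd dimensions $n=2k+1$, as shown by $S^3\times(S^2)^{k-1}$. The symmetric space $\mathsf{SU}(3)/\mathsf{SO}(3)$ has dimension $5$ and rank $2$, so the extremal manifolds in odd dimensions are not all deformations of products.
\end{remark}

\end{document}
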